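# Real rank and real linear systems require quadratic communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alice and Bob hold $n\times n$ integer matrices $A$ and $B$ with $O(\log n)$-bit entries. We prove that they must exchange $\Omega(r^2)$ bits to distinguish $\operatorname{rank}(A+B)\le r$ from the case in which $A+B$ is invertible with polynomial condition number. The bound holds with shared randomness and any number of rounds. It determines the communication complexity of approximating real rank up to a factor $\log\log n$, answering a question of Sun, Woodruff, Yang and Zhang. It also gives quadratic lower bounds for approximately solving polynomially conditioned linear systems and for distributed convex optimization. At inverse-polynomial accuracy, the latter closes, up to logarithmic factors, the gap left by Tsitsiklis and Luo in 1987.

## 1. Introduction

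Sun, Woodruff, Yang and Zhang [SWYZ] determined how many one-sided matrix-vector products are needed to approximate the rank of a real matrix. They stressed that the corresponding two-party communication problem was open, and that they knew no lower bound better than $\Omega(1)$. They hoped that matrix-vector arguments would lead to communication lower bounds. We solve their problem by that route.

Ranks are over $\mathbb R$. In our results, protocols have public coins, unlimited rounds and error probability $1/3$.

### 1.1 Previous results

**Finite fields.** Sherstov and Storozhenko [SS] proved the tight bound $\Omega(r^2\log|\mathbb F|)$ for distinguishing rank $r$ from any larger rank over a finite field $\mathbb F$. This does not transfer to $\mathbb R$, since a matrix of low rank modulo a prime can have full real rank.

**Exact singularity over the integers.** Quadratic lower bounds are known for deterministic protocols [CS] and for one-way protocols [CW]. For interactive randomized protocols, the best bounds are due to Wang [W], and they also hold for quantum protocols:

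- $\Omega(n^{3/2}\log n)$ for $O(\log n)$-bit entries, against an upper bound $O(n^2\log\log n)$;
- $\Omega(n^{3/2}\sqrt{\log n})$ for Boolean entries.

Wang's lower bound becomes quadratic only when the entries have $\Omega(n/\log n)$ bits. It concerns rank $n-1$ versus $n$, so it does not apply to approximation.

**Numerical rank.** Zhang, Wainwright and Jordan [ZWJ] considered matrices with a constant spectral gap. They proved that the deterministic complexity is $\Omega(n^2)$ and the randomized complexity is $\tilde\Theta(n)$.

**Linear systems.** The quadratic bounds in [VWW, G+] concern exact solutions or multiplicative error. For approximate null vectors, a quadratic one-way bound is known [DKS]. The lower bounds of [BHSW, DEM] allow adaptivity and approximation, but apply only to matrix-vector algorithms.

**Convex optimization.** Tsitsiklis and Luo [TL] studied minimizing $f_1+f_2$ over $[0,1]^d$ to accuracy $\epsilon$, where each player holds one convex Lipschitz function. They proved the bounds $\Omega(d\log\frac1\epsilon)$ and $O(d^2\log\frac1\epsilon\log\frac d\epsilon)$. To our knowledge, the best randomized lower bound at inverse-polynomial accuracy was $\Omega(d\log d)$ [AK].

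### 1.2 New results

Let $\mathcal M_n$ be the set of $n\times n$ integer matrices with entries of absolute value at most $n^{128}$. We have not optimized any exponent.

**Theorem 1.** Let $1\le r<n$, and let Alice and Bob hold $A,B\in\mathcal M_n$. Distinguishing $\operatorname{rank}(A+B)\le r$ from $\sigma_{\min}(A+B)\ge n$ requires $\Omega(r^2)$ bits.

This follows from a stronger statement: one low-rank random matrix hides every smaller matrix. Write $\|\cdot\|_\infty$ for the largest absolute value of an entry.

**Theorem 2 (low-rank mask).** There are constants $c,r_0>0$ with the following property. For $r_0\le r\le n$ there is a random $n\times n$ integer matrix $\mathsf N$ with $\operatorname{rank}\mathsf N\le r$ and $\|\mathsf N\|_\infty\le n^{124}$. Let $Z$ be independent of $\mathsf N$ and uniform on $\{0,\dots,n^{127}-1\}^{n\times n}$. For every integer matrix $S$ with $\|S\|_\infty\le n^{96}$, no protocol of cost $cr^2$ distinguishes the inputs
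$$(Z+\mathsf N,\,-Z)\qquad\text{and}\qquad(Z+\mathsf N+S,\,-Z)$$
with advantage more than $1/10$.

**Corollary 3.** In (a), (c) and (e), let $M=A+B$ with $A,B\in\mathcal M_n$.

- **(a) Rank.** For $2\le t\le n$, finding $\hat r\in[\operatorname{rank}(M)/t,\operatorname{rank}(M)]$ requires $\Omega(n^2/t^2)$ bits, and $O((n^2/t^2)\log\log n)$ bits suffice.
- **(b) Boolean singularity.** For $A,B\in\{0,1\}^{n\times n}$, deciding whether $A+B$ is singular requires $\Omega(n^2/\log^2n)$ bits.
- **(c) Linear systems.** Suppose $\sigma_{\min}(M)\ge n$, so that the condition number is $n^{O(1)}$. Given a public unit vector $b$, finding $x$ with $\|Mx-b\|\le1/2$ requires $\Omega(n^2)$ bits.
- **(d) Convex optimization.** For some constant $C$, minimizing $f_1+f_2$ over $[0,1]^d$ to accuracy $d^{-C}$ requires $\Omega(d^2)$ bits. This holds even for quadratics that are $1$-Lipschitz, $1$-smooth and $d^{-C}$-strongly convex.
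- **(e) Spectral sums.** Approximating $\log\det(I+M^\top M)$ within any constant factor requires $\Omega(n^2)$ bits. For small $p>0$, approximating the Schatten-$p$ quasinorm within a constant factor requires $\Omega(n^{2-O(p)})$ bits.
- **(f) Streaming.** The lower bounds in (a), (c) and (e), divided by $q$, hold for the space of $q$-pass algorithms that receive $M$ as additive updates.

Section 7 also shows that the method of [SS, W] cannot prove more than $O(n\log n)$ for the problem in Theorem 1.

### 1.3 Outline and sources of ideas

Section 3 shows that a short transcript says almost nothing about the low-order digits of a random block of a Gaussian matrix.

Section 4 gives each player a matrix, together with the location of the relevant block in the other player's matrix. We prove that, after $o(m^2)$ bits, the posterior of the low-order digits of each $m\times m$ block depends essentially on only $o(m)$ matrix-vector products. This is in the spirit of the junta theorem of [GLMWZ]. So few products cannot rule out near-singularity. That last step adapts the Schur complement idea of [BHSW] and a computation from [SST].

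Section 5 turns this into a low-rank matrix that hides rank-one perturbations.

Section 6 passes to arbitrary perturbations without the factor $n$ that a hybrid argument would lose. It combines a Poincaré-type inequality with the Pythagorean lemma of [BJKS], as in [AJP].

Our use of one-sided bounds on rectangles follows the corruption method [R]. The idea of comparing a low-rank matrix with a slight perturbation of it comes from [SWYZ].

## 2. Conventions

Throughout, $n\ge526m$ and $\varepsilon m^2\ge1$. A protocol is **cheap** if it sends at most $\varepsilon m^2$ bits. Protocols on real inputs are Borel measurable.

A quantity is **small** if it is bounded by a function of $(\varepsilon,m)$ alone that tends to $0$ as $(\varepsilon,1/m)\to(0,0)$. We write $X\approx Y$ if the total variation distance $\mathrm{TV}(X,Y)$ is small. We chain only a bounded number of such relations. Sending one extra bit at most doubles $\varepsilon$, so we ignore it.

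A *Gaussian matrix* has independent $N(0,1)$ entries. A *frame* is a matrix with orthonormal columns, which we sometimes identify with its column span. A *Haar frame* is a uniformly random one. For $\mathbb K\in\{\mathbb R,\mathbb Z\}$, the distribution $\mathrm{Box}(T)$ has independent entries uniform on $[-T,T]\cap\mathbb K$.

We use five standard facts.

**(F1)** Shifting a Gaussian matrix by $S$ changes its law by at most $\|S\|_F$ in total variation. Shifting a $\mathrm{Box}(T)$ array with $D$ entries by $S\in\mathbb K^D$ changes its law by at most $D\|S\|_\infty/T$.

**(F2)** Probability densities satisfy $\|\sqrt f-\sqrt g\|_2^2\le\|f-g\|_1\le2\|\sqrt f-\sqrt g\|_2$.

**(F3)** The transcript $\tau$ of a private-coin protocol satisfies $\Pr[\tau\mid x,y]=a_\tau(x)b_\tau(y)$. In particular, suppose $U$ and $V$ are independent given $W$, Alice's input is a function of $(W,U)$, and Bob's is a function of $(W,V)$. Then $U$ and $V$ are independent given $(W,\tau)$.

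**(F4)** Nonnegative numbers satisfy $ab\ge\bar a\bar b-|a-\bar a|\,\bar b-\bar a\,|b-\bar b|$.

**(F5)** The singular values of an $\ell\times m$ Gaussian matrix, $\ell\ge m$, lie in $\sqrt\ell\pm(\sqrt m+t)$ with probability at least $1-2e^{-t^2/2}$ [DS]. For $m<\ell$, a function of a Haar $\ell\times m$ frame that is $1$-Lipschitz in Frobenius norm exceeds its median by $t$ with probability at most $2e^{-\Omega(\ell t^2)}$ [MS].

## 3. Low-rank noise smooths the posterior

In this section $d\ge m$. Either $\mathbb K=\mathbb R$ and $\mathbb G=\mathbb R^{d\times d}$, or $\mathbb K=\mathbb Z$ and $\mathbb G=(\mathbb Z/\Lambda)^{d\times d}$. In the second case all box widths are positive integers.

**Lemma 4.** Let $u,v$ be uniform on $\{0,1\}^d$ and let $w,w'$ be uniform on $[-T,T]\cap\mathbb K$, all independent. Put $S_1=(w-w')uv^\top$. For every Hilbert-space-valued $F\in L^2(\mathbb G)$ and every $S\in\mathbb K^{d\times d}$ with $\|S\|_\infty\le T/d^2$,
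$$\|F(\cdot+S)-F\|_2^2\le O(1)\cdot\mathbb E\|F(\cdot+S_1)-F\|_2^2 .$$

*Proof.* By Plancherel's theorem it suffices to show, for each frequency $\xi$, that
$$1-\cos\langle\xi,S\rangle\le O(1)\cdot\mathbb E[1-\cos\langle\xi,S_1\rangle].$$
In the integer case, let $|\alpha|$ denote the distance from $\alpha$ to $2\pi\mathbb Z$. Let $\theta=|\xi_{ij}|$ be maximal over all entries. The left side is at most $2\min(1,T^2\theta^2)$.

Fix all coordinates of $u,v$ except $u_i,v_j$. The alternating sum of the four possible values of $u^\top\xi v$ is $\xi_{ij}$. Hence $|u^\top\xi v|\ge\theta/4$ with probability at least $1/4$. Finally,
$$\mathbb E[1-\cos((w-w')\alpha)]=1-|\mathbb Ee^{\mathrm iw\alpha}|^2=\Omega(\min(1,T^2|\alpha|^2)).\qquad\square$$

Define a random matrix of rank at most $2m$ by
$$R(T)=\sum_{a=1}^m\big(u_ag_a^\top+h_av_a^\top\big).$$
Here $u_a,v_a$ are uniform on $\{0,1\}^d$ and $g_a,h_a\sim\mathrm{Box}(T)$, all independent. Write $u=(u_a)_a$ and $v=(v_a)_a$.

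**Lemma 5.** Let $X\in\mathbb G$ have a density, and suppose $\mathrm{TV}(X,X+S)\le1/d$ whenever $\|S\|_\infty\le3dT$. Let $\tau$ take at most $2^{\varepsilon m^2}$ values. Draw $R=R(T)$ independently of $(X,\tau)$. In the integer case assume $d^4\mid T$. Then for every function $S=S(u,v)\in\mathbb K^{d\times d}$ with $\|S\|_\infty\le T/d^6$,
$$(\tau,u,v,X-R)\approx(\tau,u,v,X-R+S).$$

*Proof.* Let $T'=T/d^4$ and draw $(w_{ab})_{a,b\le m}\sim\mathrm{Box}(T')$. Put
$$R^+=R+\sum_{a,b}w_{ab}u_av_b^\top,\qquad Z=X-R^+.$$
Since $\|R^+\|_\infty\le3dT$, the joint law is within $1/d$ of the following ideal law: $Z$ is independent of $(u,v,g,h,w)$, and $\tau$ is drawn from its conditional law given $X=Z+R^+$.

Order index pairs lexicographically. In the ideal law, the chain rule gives
$$\sum_{i,j}I\big(\tau;w_{ij}\mid Z,u,v,g,h,(w_{ab})_{(a,b)>(i,j)}\big)\le\varepsilon m^2 .$$
Fix a pair $(i,j)$ whose term is at most $\varepsilon$, and define
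$$R_0=\sum_{a<i}u_ag_a^\top+\sum_{b<j}h_bv_b^\top,\qquad L=R_0+\sum_{a<i\text{ or }b<j}w_{ab}u_av_b^\top .$$
Every $w_{ab}$ absent from $L$ has $a\ge i$ and $b\ge j$. Therefore $Z'=X-L-w_{ij}u_iv_j^\top$ is a function of the conditioning variables. By Pinsker's inequality, $w_{ij}$ is independent of $(\tau,u,v,Z')$ up to a small error. The same is then true in the original law, to which we now return.

Let $w'$ be a fresh copy of $w_{ij}$. Swapping the last two coordinates of $(\tau,u,v,Z',w_{ij},w')$ changes its law by a small amount. The pair $(w_{ij},w')$ is independent of $(\tau,u,v,X,L)$. So, with $S_1=(w_{ij}-w')u_iv_j^\top$,
$$(\tau,u,v,w_{ij},w',X-L)\approx(\tau,u,v,w_{ij},w',X-L+S_1).\tag{1}$$

The matrix $L$ is obtained from $R_0$ by adding $\sum_bw_{ab}v_b$ to $g_a$ for $a<i$, and adding $\sum_{a\ge i}w_{ab}u_a$ to $h_b$ for $b<j$. By (F1), these shifts cost at most $2md\cdot mT'/T\le2/d$. Thus (1) also holds with $R_0$ in place of $L$.

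Given $(u,v)$, let $F$ be the square root of the density of $(\tau,X-R_0)$, viewed as a vector-valued function on $\mathbb G$. It depends only on $(u_a)_{a<i}$ and $(v_b)_{b<j}$, so it is independent of $S_1$. By (1) and (F2), $\mathbb E\|F(\cdot+S_1)-F\|_2^2$ is small. Applying Lemma 4 to each $F$ shows that
$$\mathbb E\sup_{\|S\|_\infty\le T/d^6}\|F(\cdot+S)-F\|_2^2$$
is small. By (F2), this proves the lemma with $R_0$ in place of $R$. Given $(u,v)$, the matrix $R-R_0$ is independent of $(\tau,X,R_0)$, so we may subtract it on both sides. $\square$

**Lemma 6.** Let $d>m$ and $0<\eta\le d^{-11}$. Let $X=X^c+\eta X^f$, where $X^c/\sqrt{1-\eta^2}$ and $X^f$ are independent $d\times d$ Gaussian matrices. Let $\tau$ be a function of $X$ with at most $2^{\varepsilon m^2}$ values. Let $P,Q$ be independent Haar $d\times(d-m)$ frames, and put $Z=P^\top X^cQ$ and $E=P^\top X^fQ$. If $E'$ is a fresh Gaussian matrix, then
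$$(\tau,P,Q,Z,E)\approx(\tau,P,Q,Z,E').$$

*Proof.* Let $O_1,O_2$ be independent Haar orthogonal matrices. Condition on $O_1,O_2,E'$ and apply Lemma 5 to $O_1^\top XO_2$ with $T=d^{-4}$. Its hypothesis holds by (F1).

Choose $d\times(d-m)$ frames $P_0(u)$ and $Q_0(v)$ orthogonal to all the $u_a$ and all the $v_a$ respectively. Then $P_0^\top RQ_0=0$. The frames $O_1P_0$ and $O_2Q_0$ are Haar and independent of each other and of $X$, so we may take them to be $P$ and $Q$.

Use the shift $S=-\eta P_0E'Q_0^\top$. Except with small probability, $\|S\|_\infty\le\eta d\le T/d^6$. Writing $\bar X=P^\top XQ$, we obtain
$$(\tau,P,Q,\bar X-\eta E',E')\approx(\tau,P,Q,\bar X,E').\tag{2}$$

Given $(X,P,Q)$, the entries of $E$ are independent with laws $N(\eta\bar X_{ij},1-\eta^2)$. Replacing $E$ by $E'$ while keeping $(X,P,Q)$ therefore costs $O(d\eta)$ in total variation. Since $Z=\bar X-\eta E$, the tuple $(\tau,P,Q,Z,E)$ is close to the left side of (2), and hence to the right side. There the last coordinate is an independent Gaussian matrix, which proves the lemma. $\square$

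## 4. Cheap protocols cannot detect near-singularity

### 4.1 The input distribution

Put $\eta=n^{-11}$. Define a distribution $\nu$ as follows.

1. Draw independent Haar $65m\times m$ frames $P_1,Q_1,P_2,Q_2$.
2. Draw an $m\times m$ matrix $Z$ with independent $N(0,1-\eta^2)$ entries.
3. For $i=1,2$, independently draw a $65m\times65m$ matrix $X_i^c$ with independent $N(0,1-\eta^2)$ entries, conditioned on $P_i^\top X_i^cQ_i=Z$.
4. Put $X_i=X_i^c+\eta X_i^f$, where $X_1^f,X_2^f$ are fresh Gaussian matrices.

Alice receives $(X_1,P_2,Q_2)$ and Bob receives $(X_2,P_1,Q_1)$. Each $X_i^c$ on its own has independent entries and is independent of the frames. Put $E_i=P_i^\top X_i^fQ_i$. The matrix of interest is
$$\Gamma=P_1^\top X_1Q_1-P_2^\top X_2Q_2=\eta(E_1-E_2).$$

For the analysis, generate the frames as $P_i=\bar P_iU_i$ and $Q_i=\bar Q_iV_i$. Here $\bar P_i,\bar Q_i$ are Haar $65m\times64m$ frames and $U_i,V_i$ are Haar $64m\times m$ frames, all independent. Define the enlarged blocks
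$$\bar Z_i=\bar P_i^\top X_i^c\bar Q_i,\qquad\bar E_i=\bar P_i^\top X_i^f\bar Q_i .$$
Let $\mathcal D$ consist of all these frames together with $\bar Z_1,\bar Z_2$.

Let $\tau$ be the transcript of a cheap deterministic protocol. The pairs $(X_1^c,X_1^f)$ and $(X_2^c,X_2^f)$ are independent given $\mathcal D$. By (F3), $E_1$ and $E_2$ are independent given $(\mathcal D,\tau)$. Let $f_1,f_2$ be their conditional densities. In this section, densities and norms of functions are taken with respect to standard Gaussian measure.

### 4.2 The posterior depends on few matrix-vector products

A function of a matrix $E$ is a **$k$-junta** if it depends only on $(\Pi E,E\Pi')$ for some orthogonal projections $\Pi,\Pi'$ of rank at most $k$. Thus it is determined by $k$ left and $k$ right matrix-vector products.

**Lemma 7.** Let $k=\lceil\sqrt\varepsilon\,m\rceil$. There are probability densities $\bar f_1,\bar f_2$, chosen using $(\mathcal D,\tau)$ and independent randomness, such that each $\bar f_i$ is a $k$-junta and $\mathbb E\|f_i-\bar f_i\|_1$ is small.

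The idea is as follows. By Lemma 6, the posterior of the enlarged block depends only on the rows $U$ and columns $V$. But this posterior is the same function for every $(U,V)$ consistent with the transcript. It can therefore depend only on directions common to independent samples of $(U,V)$, and there are few such directions.

*Proof.* By symmetry take $i=1$, and drop this index. Let $W=(P_2,Q_2,\bar P,\bar Q,\bar Z)$.

The matrix $X_2^c$ depends on $X^c$ only through $Z=U^\top\bar ZV$. Hence, given $W$, the pair $(X^c,X^f)$ is independent of the collection formed by $U,V$ and all variables with index $2$. By (F3), this remains true given $(W,\tau)$.

Let $h$ be the density of $\bar E$ given $(W,\tau)$. By this independence, $h$ is also its density given $(W,\tau,U,V)$, and given $(\mathcal D,\tau)$. Let $\pi$ be the law of $(U,V)$ given $(W,\tau)$.

For subspaces $\mathcal U,\mathcal V\subseteq\mathbb R^{64m}$, let $\mathsf J_{\mathcal U,\mathcal V}$ integrate out the block $\mathcal U^\perp\otimes\mathcal V^\perp$ of $\bar E$. This operator is the orthogonal projection onto functions of $(\Pi_{\mathcal U}\bar E,\bar E\Pi_{\mathcal V})$. Put
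$$\delta(\mathcal U,\mathcal V)=\|\sqrt h-\mathsf J_{\mathcal U,\mathcal V}\sqrt h\|_2 .$$
Enlarging either subspace can only decrease $\delta$.

**Step 1: $\mathbb E\,\delta(U,V)$ is small.** Condition on
$$\Omega=(P,Q,U,V,P_2,Q_2,X_2,\ P^\top X^c,\ X^cQ,\ P^\top X^f,\ X^fQ).$$
What remains of $X^c$ and $X^f$ is their blocks on $P^\perp\otimes Q^\perp$. These blocks have order $d=64m$ and are distributed as in Lemma 6. The transcript is a function of the corresponding block of $X$.

Let $U_\perp,V_\perp$ be frames complementary to $U,V$. Then $\bar PU_\perp$ and $\bar QV_\perp$ are independent Haar frames with $d-m$ columns in $P^\perp$ and $Q^\perp$. By Lemma 6, up to a small error, $U_\perp^\top\bar EV_\perp$ is a Gaussian matrix independent of
$$(\Omega,\tau,\bar P,\bar Q,U_\perp^\top\bar ZV_\perp).$$
This tuple determines $(W,\tau,U,V,U^\top\bar E,\bar EV)$. Hence $\mathbb E\|h-\mathsf J_{U,V}h\|_1$ is small. The claim follows because, by (F2),
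$$\delta(U,V)^2\le\big\|\sqrt h-\sqrt{\mathsf J_{U,V}h}\big\|_2^2\le\|h-\mathsf J_{U,V}h\|_1 .$$

**Step 2: approximate intersections.** Let $\mathcal U\wedge\mathcal U'\subseteq\mathcal U$ be spanned by the eigenvectors of $\Pi_{\mathcal U}\Pi_{\mathcal U'}\Pi_{\mathcal U}$ with eigenvalue greater than $1/2$. We claim that
$$\delta(\mathcal U\wedge\mathcal U',\mathcal V)\le2\delta(\mathcal U,\mathcal V)+2\delta(\mathcal U',\mathcal V).\tag{3}$$
By transposition, the analogous bound then holds in the second argument.

Let $\mathsf J,\mathsf J',\mathsf J_0$ be the projections for $\mathcal U,\mathcal U',\mathcal U\wedge\mathcal U'$, each paired with $\mathcal V$. Let $\delta,\delta',\delta_0$ be the corresponding distances, and put $F=\mathsf J\sqrt h$.

Choose an orthonormal eigenbasis $(e_a)$ of $\mathcal U$, with eigenvalues $\lambda_a\in[0,1]$, and an orthonormal basis $(e'_b)$ of $\mathcal V^\perp$. Then $F$ is a function of $\bar E\Pi_{\mathcal V}$ and the coordinates $x_{ab}=e_a^\top\bar Ee'_b$. On such functions, $\mathsf J\mathsf J'$ averages over the substitution
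$$x_{ab}\mapsto\lambda_ax_{ab}+\sqrt{1-\lambda_a^2}\,\gamma_{ab},$$
where the $\gamma_{ab}$ are independent standard Gaussians. It therefore multiplies the Hermite polynomial of multidegree $(j_{ab})$ by $\prod_{a,b}\lambda_a^{j_{ab}}$.

This multiplier lies in $[0,1]$, and it is at most $1/2$ on every Hermite component of $F-\mathsf J_0F$. Consequently
$$\tfrac12\|F-\mathsf J_0F\|_2^2\le\langle F,F-\mathsf J\mathsf J'F\rangle=\|F-\mathsf J'F\|_2^2\le\|F-\mathsf J'\sqrt h\|_2^2\le(\delta+\delta')^2 .$$
Since $\delta_0^2=\delta^2+\|F-\mathsf J_0F\|_2^2$, inequality (3) follows.

**Step 3: intersections are low-dimensional.** Fix a $64m\times m$ frame $U$ and let $U'$ be a Haar frame of the same shape. Let $\phi(U')$ be the Frobenius distance from $U^\top U'$ to the set of matrices of operator norm at most $1/2$. The function $\phi$ is $1$-Lipschitz.

Write $U'=G(G^\top G)^{-1/2}$ with $G$ Gaussian. By (F5), with probability tending to one,
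$$\|U^\top U'\|\le\frac{\|U^\top G\|}{\sigma_{\min}(G)}\le\frac{3\sqrt m}{6\sqrt m}=\frac12 .$$
So $\phi$ has median zero for large $m$.

If $\dim(U\wedge U')\ge j$, then $U^\top U'$ has $j$ singular values above $1/\sqrt2$, so $\phi\ge\sqrt j/5$. By (F5), this has probability at most $2e^{-c_1mj}$ for a constant $c_1>0$. Thus $\mathbb E\exp(\frac12c_1m\dim(U\wedge U'))\le2$ for large $m$. The variational formula for relative entropy now gives, for every law $\mu$ of $U'$,
$$\mathbb E_{U'\sim\mu}\dim(U\wedge U')=O\!\left(\frac{\mathrm{KL}(\mu\,\|\,\mathrm{Haar})+1}{m}\right).\tag{4}$$

**Step 4: resampling.** Given $(W,\tau)$, draw $V^1,V^2$ independently from the $V$-marginal of $\pi$. For $s=1,2$, draw $U^s,\tilde U^s$ independently from $\pi(\cdot\mid V^s)$. Set
$$\mathcal U_*=(U^1\wedge\tilde U^1)+(U^2\wedge\tilde U^2),\qquad\mathcal V_*=V^1\wedge V^2 .$$
Each of the four pairs $(U^s,V^s)$ and $(\tilde U^s,V^s)$ has law $\pi$. Apply (3) in the first argument, enlarge that argument to $\mathcal U_*$, and then apply (3) in the second argument. This gives
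$$\mathbb E\,\delta(\mathcal U_*,\mathcal V_*)\le16\,\mathbb E\,\delta(U,V),$$
which is small.

Given $W$ alone, $U$ and $V$ are independent Haar frames. The expected relative entropies needed in (4) are therefore $I(U;\tau\mid W,V)$ and $I(V;\tau\mid W)$. Both are at most $\varepsilon m^2$. Hence $\mathcal U_*$ and $\mathcal V_*$ have expected dimension $O(\varepsilon m)$. By Markov's inequality, both dimensions are at most $k$ except with probability $O(\sqrt\varepsilon)$.

**Step 5: restriction to the true block.** Put $\mathsf J_*=\mathsf J_{\mathcal U_*,\mathcal V_*}$ and $\bar h=\mathsf J_*h$. By Cauchy–Schwarz, $\|h-(\mathsf J_*\sqrt h)^2\|_1\le2\delta(\mathcal U_*,\mathcal V_*)$. Since $\mathsf J_*$ is an $L^1$ contraction that fixes $(\mathsf J_*\sqrt h)^2$,
$$\|h-\bar h\|_1\le4\delta(\mathcal U_*,\mathcal V_*).$$

The map $\bar E\mapsto U^\top\bar EV=E$ sends the density $h$ to $f_1$. Let $\bar f_1$ be the image of $\bar h$. Then $\|f_1-\bar f_1\|_1\le\|h-\bar h\|_1$.

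If $x\perp U^\top\mathcal U_*$, then $Ux\perp\mathcal U_*$, and similarly on the right. So the block of $E$ on $(U^\top\mathcal U_*)^\perp\otimes(V^\top\mathcal V_*)^\perp$ is part of the block integrated out by $\mathsf J_*$. Under $\bar h$, it is Gaussian and independent of the rest of $E$.

Thus $\bar f_1$ is a $k$-junta whenever both dimensions are at most $k$. In the remaining case, replace it by the constant $1$. $\square$

### 4.3 Planting a tiny singular value

Put $\beta=n^{-250}$. For an invertible matrix $S$ of any order, define
$$\psi(S)=\Pr_x\big[\|S^{-1}x\|\ge1/\beta\big],$$
where $x$ is a standard Gaussian vector. This probability is nondecreasing in each singular value of $S^{-1}$. It can therefore only decrease when $S^{-1}$ is multiplied by an orthogonal projection or replaced by a submatrix.

**Lemma 8.** Let $G$ be a $d\times d$ Gaussian matrix with $d\le m$, let $C$ be fixed, and let $\sigma\ge1$. Then
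$$\mathbb E\,\psi(C+\sigma G)\le\frac\beta\sigma\sqrt{2m/\pi}.$$
If $\operatorname{rank}C\le j$ and $d-j\ge m/2$, then, as $m\to\infty$,
$$\mathbb E\,\psi(C+\sigma G)\ge(1-o(1))\frac\beta\sigma\sqrt{2(d-j)/\pi}.$$

*Proof.* Put $S=C+\sigma G$, fix $x$, and rotate $x$ to the first coordinate axis. Then $\|S^{-1}x\|$ equals $\|x\|$ divided by the distance from the first row of $S$ to the span of the other rows. Given those rows, this distance has the law of $|\mu+\sigma\gamma|$ with $\gamma\sim N(0,1)$. Moreover, $\mu=0$ if $x^\top C=0$.

The distance is at most $\beta\|x\|$ with probability at most $\sqrt{2/\pi}\,\beta\|x\|/\sigma$. Averaging over $x$ gives the upper bound.

For the lower bound, first project $x$ onto a $(d-j)$-dimensional subspace of $\ker C^\top$. Then use $\Pr[|\gamma|\le t]\ge\sqrt{2/\pi}\,(t-t^3/6)$ and average over $x$. $\square$

In particular, $\bar\psi:=\mathbb E_\nu\psi(E_1-E_2)=(1-o(1))\beta\sqrt{m/\pi}$. Let $\nu_*$ be $\nu$ reweighted by $\psi(E_1-E_2)/\bar\psi$.

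**Proposition 9.** The transcript laws of a cheap protocol under $\nu$ and $\nu_*$ are at small total variation distance.

*Proof.* By fixing the coins, we may assume that the protocol is deterministic. The likelihood ratio of $(\mathcal D,\tau)$ is
$$\rho=\frac1{\bar\psi}\int\psi(E_1-E_2)f_1(E_1)f_2(E_2).$$
Choose orthonormal coordinates in which both juntas from Lemma 7 depend only on the first $2k$ rows and columns.

Let $S'$ be the Schur complement of the leading $2k\times2k$ block of $S=E_1-E_2$. It exists almost everywhere. Its inverse is a submatrix of $S^{-1}$, so $\psi(S)\ge\psi(S')$. Given the first $2k$ rows and columns of $E_1$ and $E_2$,
$$S'=C+G_1-G_2,\qquad\operatorname{rank}C\le2k,$$
where $G_i$ is the remaining block of $E_i$.

Apply (F4) to $f_1f_2$. The juntas do not depend on $G_1,G_2$, so Lemma 8 with $\sigma=\sqrt2$ bounds the main term:
$$\int\psi(S')\bar f_1\bar f_2\ge(1-o(1))\,\bar\psi\,\sqrt{1-4k/m}.$$
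In the first error term, integrate over $G_2$ first. Lemma 8 with $\sigma=1$ gives
$$\int\psi(S')\,|f_1-\bar f_1|\,\bar f_2\le2\bar\psi\,\|f_1-\bar f_1\|_1 .$$
The second error term is symmetric. Therefore
$$\rho\ge(1-o(1))\sqrt{1-4k/m}-2\|f_1-\bar f_1\|_1-2\|f_2-\bar f_2\|_1 .$$
The total variation distance is at most $\mathbb E_\nu(1-\rho)_+$, which is small by Lemma 7. $\square$

We will need three properties of $\nu_*$.

- **(P1)** The frames are Haar and independent of $\Gamma$. This holds because they are independent of $(E_1,E_2)$ under $\nu$.
- **(P2)** Each $X_i$ has density at most $2$ relative to Gaussian measure. This follows by integrating the weight over $E_{3-i}$ and using Lemma 8.
- **(P3)** $\sigma_{\min}(\Gamma)\le\sqrt\beta$ except with small probability. Indeed, if $\sigma_{\min}(S)\ge\sqrt\beta$, then $\psi(S)\le\beta^2\,\mathbb E\|x\|^4\le3m^2\beta^2$, which is negligible compared with $\bar\psi$.

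## 5. Hiding a rank-one matrix

From now on $\mathbb K=\mathbb Z$, $\Lambda=n^{127}$ and $\mathbb G=(\mathbb Z/\Lambda)^{n\times n}$. The letter $Z$ denotes a uniform element of $\mathbb G$, and $\kappa\sim\mathrm{Box}(n^{86})$. We write $\Pi(x,y)$ for the transcript of a protocol $\Pi$.

**Proposition 10.** There is a random integer matrix $N$ with $\operatorname{rank}N\le261m$ and $\|N\|_\infty\le8n^{123}$ that has the following property. For every cheap private-coin protocol $\Pi$ on $\mathbb G\times\mathbb G$, and every integer matrix $S$ with $\operatorname{rank}S\le1$ and $\|S\|_\infty\le n^{101}$,
$$\big(Z,\ \Pi(Z+N+\kappa+S,\,Z)\big)\approx\big(Z,\ \Pi(Z+N+\kappa,\,Z)\big).$$
Here $Z,N,\kappa$ are independent. The same holds with the players exchanged.

*Proof.* **Linearization.** For an input of Section 4, put
$$\Delta=\begin{pmatrix}X_1&0\\0&-X_2\end{pmatrix},\quad\mathbf P=\binom{P_1}{P_2},\quad\mathbf Q=\binom{Q_1}{Q_2},\quad M=\begin{pmatrix}\Delta&-I&0\\-I&0&\mathbf Q\\0&\mathbf P^\top&0\end{pmatrix}.$$
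Then $\Gamma=\mathbf P^\top\Delta\mathbf Q$, and $M$ has order $s=261m$. Each entry of $M$ is known to a player, so $M=M_A+M_B$, where Alice knows $M_A$ and Bob knows $M_B$.

Draw the input from $\nu_*$. Let $p,q$ be unit left and right singular vectors of $\Gamma$ for $\sigma=\sigma_{\min}(\Gamma)$. Let $M_0$ be $M$ with its bottom right block replaced by $-\sigma pq^\top$. Direct multiplication shows that
$$(\mathbf Pp,\ \Delta^\top\mathbf Pp,\ p)\qquad\text{and}\qquad(\mathbf Qq,\ \Delta\mathbf Qq,\ q)$$
are left and right kernel vectors of $M_0$.

By (P1), the first coordinate of each is a coordinate of a uniform unit vector in $\mathbb R^{65m}$. It has absolute value at least $1/n$ except with small probability. Combining this with (P2), (P3) and (F5), the following hold except with small probability:

- $\|M-M_0\|\le n^{-125}$ and $\|M_0\|\le n$;
- $M_0$ has left and right kernel vectors $(1,p')$ and $(1,q')$ of norm at most $n^2$.

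**Definition of $N$.** Let $M'$ be $M_0$ without its first row and column. Let $G',H'$ be independent $n\times(s-1)$ Gaussian matrices, and put $K=n^{40}$. With entrywise rounding, define
$$N_0=G'M'H'^\top,\qquad N=\lfloor KG'\rfloor\,\lfloor KM'\rfloor\,\lfloor KH'\rfloor^\top .$$
If one of $G',M',H'$ has norm greater than $n$, set $N=0$ instead. This event has small probability. The stated rank and entry bounds hold. Each rounding error has operator norm at most $n$, so outside this event
$$\|N-K^3N_0\|_\infty\le7K^2n^3=7n^{83}.\tag{5}$$

**Embedding $S$.** Put $\zeta=n^{-12}$. Write $S=K^3\zeta\,xy^\top$ with $\|x\|=\|y\|\le n^{-3}$. Let $G=[x,G']$ and $H=[y,H']$. The kernel relations give
$$GM_0H^\top=(G'-xp'^\top)\,M'\,(H'-yq'^\top)^\top .$$
Both shifts have Frobenius norm at most $1/n$. By (F1), applied conditionally on $M_0$,
$$GM_0H^\top\approx N_0.\tag{6}$$

**Simulation.** Fix any set $\mathcal T$ of pairs $(Z,\tau)$. For $z\in\{0,1\}$, define a protocol $\Pi_z$ on the inputs of Section 4. The players publicly draw $G',H'$ and a uniform $Z_0\in\mathbb G$. They run $\Pi$ on
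$$Z_0+\lfloor K^3G(M_A+z\zeta e_1e_1^\top)H^\top\rfloor+\kappa\qquad\text{and}\qquad Z:=Z_0-\lfloor K^3GM_BH^\top\rfloor .$$
Bob then announces whether $(Z,\tau)\in\mathcal T$.

Passing from $\Pi_0$ to $\Pi_1$ amounts to adding $\zeta$ to the top left entry of $X_1$. Under $\nu$, the matrix $X_1$ contains the independent summand $\eta X_1^f$, so this changes the input law by at most $\zeta/\eta=1/n$. Applying Proposition 9 to both protocols, we see that their acceptance probabilities under $\nu_*$ also differ by a small amount.

Alice's simulated input is $Z+J+\kappa+zS$, where
$$J=\lfloor K^3GM_AH^\top\rfloor+\lfloor K^3GM_BH^\top\rfloor .$$
Here $Z$ is uniform and independent of $(J,\kappa)$. Under $\nu_*$, we have $\|J-K^3GM_0H^\top\|_\infty\le3$ except with small probability. By (F1), $\kappa$ absorbs shifts of size $O(n^{83})$ at a cost of $O(1/n)$. So (6) and (5) give
$$J+\kappa\ \approx\ \lfloor K^3GM_0H^\top\rfloor+\kappa\ \approx\ \lfloor K^3N_0\rfloor+\kappa\ \approx\ N+\kappa .$$

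Thus the two distributions in the proposition give nearly the same probability to $\mathcal T$. Since $\mathcal T$ was arbitrary, they are close in total variation. To exchange the players, apply the result to the protocol with their roles swapped. $\square$

## 6. Hiding every matrix: proof of Theorem 2

Two tasks remain. We must allow $S$ to have any rank, and we must remove the full-rank noise $\kappa$.

Fix a cheap deterministic protocol $\Pi$ on $\mathbb G\times\mathbb G$. Let $R=R(n^{92})$, with $d=n$. Then $\operatorname{rank}R\le2m$ and $\|R\|_\infty\le n^{93}$.

Let $p(x,y)$ be the transcript distribution when each player first adds a private, independent copy of $N+R$ to their input. By (F3),
$$p(x,y)_\tau=a_\tau(x)b_\tau(y).$$
Define $p^\kappa(x,y)$ in the same way, with $N+R+\kappa$ in place of $N+R$.

For transcript distributions indexed by $Z$, write $\simeq$ if their total variation distance, averaged over uniform $Z$, is small. Such a relation is preserved when $Z$ is translated by a fixed matrix.

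**Step 1: arbitrary shifts, with $\kappa$ present.** We show that, for every integer $S$ with $\|S\|_\infty\le n^{97}$,
$$p^\kappa(Z+S,Z)\simeq p^\kappa(Z,Z)\simeq p^\kappa(Z,Z+S).\tag{7}$$

For $S_1$ of rank at most one with $\|S_1\|_\infty\le n^{101}$, Proposition 10 gives both relations, with the remaining noise treated as private coins. Consequently
$$p^\kappa(Z+S_1,Z+S_1)\simeq p^\kappa(Z+S_1,Z)\simeq p^\kappa(Z,Z).$$
Apply (F2) and Lemma 4 to $F(Z)=\sqrt{p^\kappa(Z,Z)}$, with $T=n^{99}$. We find that $\mathbb E_Z\|F(Z+S)-F(Z)\|^2$ is small whenever $\|S\|_\infty\le n^{97}$.

Every private-coin protocol satisfies the Pythagorean inequality [BJKS]. For $p^\kappa$ it reads
$$\big\|\sqrt{p^\kappa(x,y)}-\sqrt{p^\kappa(x',y)}\big\|^2+\big\|\sqrt{p^\kappa(x,y')}-\sqrt{p^\kappa(x',y')}\big\|^2\le2\big\|\sqrt{p^\kappa(x,y)}-\sqrt{p^\kappa(x',y')}\big\|^2 .$$
It follows from (F3) by summing $\sqrt{aa'}(b+b')\ge2\sqrt{aa'bb'}$ over transcripts. Taking $x=y=Z$ and $x'=y'=Z+S$ proves the first relation in (7). The second is symmetric.

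**Step 2: removing $\kappa$ from one player.** Let $\omega\sim\mathrm{Box}(n^{96})$, and put
$$\bar a_\tau(Z)=\mathbb E\,a_\tau(Z+\omega),\qquad\bar b_\tau(Z)=\mathbb E\,b_\tau(Z+\omega).$$
Products such as $a(x)\bar b(Z)$ and $\bar a(Z)\bar b(Z)$ are probability distributions on transcripts. We claim that, for every fixed integer $S$ with $\|S\|_\infty\le n^{96}$,
$$a(Z+S)\bar b(Z)\simeq\bar a(Z)\bar b(Z),\qquad\bar a(Z)b(Z+S)\simeq\bar a(Z)\bar b(Z).\tag{8}$$
By symmetry it suffices to prove the first relation.

Let $X$ be uniform on $\mathbb G$ and let
$$\tau=\Pi(X+N,\ X-S+\omega+N'+R'),$$
where primes denote independent copies. Draw $R$ independently of $(X,\tau)$. Fix an integer $S'$ with $\|S'\|_\infty\le n^{86}$, and put $Z=X-R-S-S'$. This matrix is uniform and independent of all the noise. In terms of $Z$, the two inputs are
$$Z+S+S'+N+R\qquad\text{and}\qquad Z+(\omega+R+S')+N'+R'.$$
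By (F1), replacing $\omega+R+S'$ by $\omega$ costs at most $2/n$. So $(Z,\tau)$ is within $2/n$ of the law in which $Z$ is uniform and $\tau\sim a(Z+S+S')\bar b(Z)$.

On the other hand, Lemma 5 says that the law of $(X-R-S-S',\tau)$ is close to its law for $S'=0$. Hence
$$a(Z+S)\bar b(Z)\simeq a(Z+S+S')\bar b(Z).$$
Average over $S'=\kappa$. By (F1), we may also add an independent copy of $\kappa$ to Bob's $\omega$. This gives
$$a(Z+S)\bar b(Z)\simeq\mathbb E_\omega\,p^\kappa(Z+S,Z+\omega)\simeq\mathbb E_\omega\,p^\kappa(Z+\omega,Z+\omega).$$
The last step is (7) with the shift $S-\omega$.

The right side does not depend on $S$. Averaging over $S\sim\mathrm{Box}(n^{96})$ shows that it is also close to $\bar a(Z)\bar b(Z)$. This proves (8).

**Step 3: combining the two players.** By (F4), for every $Z$ and $\tau$,
$$a_\tau(Z+S)b_\tau(Z)\ \ge\ \bar a_\tau\bar b_\tau-|a_\tau(Z+S)-\bar a_\tau|\,\bar b_\tau-\bar a_\tau\,|b_\tau(Z)-\bar b_\tau|,$$
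where the barred quantities are evaluated at $Z$. By (8), the two error terms are small after summing over $\tau$ and averaging over $Z$.

Both $p(Z+S,Z)$ and $\bar a(Z)\bar b(Z)$ are probability distributions. So this one-sided bound implies $p(Z+S,Z)\simeq\bar a(Z)\bar b(Z)$. Comparing with $S=0$ gives
$$p(Z+S,Z)\simeq p(Z,Z)\qquad\text{whenever }\|S\|_\infty\le n^{96}.\tag{9}$$

**Conclusion.** Take $m=\lfloor r/526\rfloor$ and
$$\mathsf N=N+R-N'-R'.$$
Then $\operatorname{rank}\mathsf N\le2(261+2)m\le r$ and $\|\mathsf N\|_\infty\le n^{124}$. Relation (9) implies that cheap protocols cannot distinguish $(Z+\mathsf N+S,Z)$ from $(Z+\mathsf N,Z)$ in $\mathbb G$.

Represent residues by $0,\dots,\Lambda-1$, and let Bob negate his matrix. Some entry wraps around with probability at most $2/n$, so the same conclusion holds over the integers. Randomized protocols are mixtures of deterministic ones. Finally, fix $\varepsilon$ small enough and $r_0$ large enough that the total error is at most $1/10$. $\square$

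## 7. Consequences

**Proof of Theorem 1.** For $r<r_0$ the claim is trivial. Otherwise, draw an integer matrix $S\sim\mathrm{Box}(n^4)$ and put $M=\mathsf N+S$.

Condition on $\mathsf N$ and on all rows of $M$ but one. Choose a unit vector orthogonal to the conditioned rows. One of its coordinates has absolute value at least $n^{-1/2}$. So the remaining row lies within distance $n^{3/2}$ of their span with probability at most $(2n^2+1)/(2n^4+1)$.

With probability at least $1-2/n$, all $n$ such distances therefore exceed $n^{3/2}$. The sum of their inverse squares is $\|M^{-1}\|_F^2$, so in this case $\sigma_{\min}(M)\ge n$.

A protocol for the problem thus distinguishes $S=0$ from some fixed $S$ with advantage at least $1/3-2/n$. All inputs lie in $\mathcal M_n$, and Theorem 2 applies. $\square$

**Proof of Corollary 3.**

**(a)** The lower bound is Theorem 1 with $r=\lceil n/t\rceil-1$; it is trivial when $n/t$ is bounded. The upper bound combines a two-sided sketch [CW] with a count of prime-power divisors, as in [W].

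Put $d=\lceil2n/t\rceil$ and $\rho=\min(d,\operatorname{rank}M)$, so that $\rho\ge2\operatorname{rank}(M)/t$. Publicly draw $d\times n$ matrices $L,L'$ with entries uniform on $\{1,\dots,100n\}$. By the Schwartz–Zippel lemma, the leading $\rho\times\rho$ minor of $LML'^\top$ is nonzero with probability at least $0.98$. Its absolute value is $n^{O(\rho)}$.

If the sketch has rank below $\rho/2$ modulo a prime $p$, then $p^{\lceil\rho/2\rceil}$ divides this minor. There are only $O(\log n)$ such primes. Choose $p$ at random among the first $C\log n$ primes, for a large constant $C$. Alice sends $LAL'^\top\bmod p$, using $O(d^2\log\log n)$ bits. Bob outputs the rank of the sketch modulo $p$.

**(b)** Given $A,B\in\mathcal M_n$, write $A=\sum_{j<\ell}2^j(A_j^+-A_j^-)$ with Boolean matrices $A_j^\pm$ and $\ell=O(\log n)$. Expand $B$ in the same way. Consider the following system in vectors $x_j,y_j,y'_j\in\mathbb R^n$:
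$$x_j+y_j=0,\quad x_j+y'_j=0\quad(j<\ell),\qquad x_{j+1}+y_j+y'_j=0\quad(j<\ell-1),$$
$$\sum_j\big((A_j^++B_j^+)x_j+(A_j^-+B_j^-)y_j\big)=0 .$$
Its matrix is square of order $3\ell n$ and is a sum of two Boolean matrices, one known to each player. The first equations force $x_j=2^jx_0$, and the last becomes $(A+B)x_0=0$. So this matrix is singular exactly when $A+B$ is. Apply Theorem 1, padding with an identity block for other orders.

**(c)** Take $r=\lfloor n/100\rfloor$ in Theorem 1, and run the solver on a random standard basis vector $b$. In the invertible case, a correct answer has $\|x\|\le1$. Using $O(n\log n)$ more bits, the players round any such $x$ to precision $n^{-O(1)}$ and test whether $\|Mx-b\|\le0.6$.

In the low-rank case, the projection of $b$ onto the range of $M$ has expected squared norm at most $1/100$. Passing the test requires this squared norm to be at least $0.64$, which has probability at most $1/64$. The test therefore solves the problem of Theorem 1.

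**(d)** Take an instance of (c) and put $L=n^{129}\ge\|A\|,\|B\|$. On $[-1,1]^{2n}$ define
$$f_1=\|Ax-Ly\|^2+\|(x,y)\|^2,\qquad f_2=\|Bx+Ly-b\|^2+\|(x,y)\|^2 .$$
At $x=M^{-1}b$ and $y=Ax/L$, their sum is at most $4/n^2$. For large $n$, any minimizer to accuracy $1/10$ therefore satisfies
$$\|Mx-b\|^2\le2(f_1+f_2)\le1/4 .$$
Map the cube affinely to $[0,1]^{2n}$ and divide both functions by a sufficiently large fixed power of $n$. For odd $d$, add a dummy variable.

**(e)** In the invertible case of Theorem 1, $\log\det(I+M^\top M)\ge2n\log n$ and $\|M\|_{S_p}\ge n^{1+1/p}$. In the low-rank case, these quantities are $O(r\log n)$ and at most $2n^{129}r^{1/p}$. For the first, take $r$ to be a small constant multiple of $n$. For the second, take $r=\lfloor n^{1-129p}\rfloor$.

**(f)** Stream the entries of $A$ and then those of $B$. The players simulate $q$ passes by exchanging the memory state at most $2q$ times. $\square$

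### Why the earlier method cannot give Theorem 1

Consider $F(M)=\det(M)^2/\det(I+M^\top M)$. It lies in $[0,1]$ everywhere, vanishes on singular matrices, and is at least $1-1/n$ when $\sigma_{\min}(M)\ge n$. For independent standard Gaussian vectors,
$$\det(I+M^\top M)^{-1}=\mathbb E\,e^{\mathrm i(u^\top Mv+u'^\top Mv')}.$$
When $M=A+B$, this is an average of products of a unimodular function of $A$ and a unimodular function of $B$. Also, $\det(A+B)^2$ is a sum of $n^{O(n)}$ monomials, each bounded by $n^{O(n)}$.

Hence the matrix $(F(A+B))_{A,B\in\mathcal M_n}$ has factorization norm $\gamma_2\le n^{O(n)}$. The generalized discrepancy method, which underlies [SS, W], can therefore certify only $O(n\log n)$ bits for the problem in Theorem 1.

### What remains open

Our lower bounds are for classical protocols. They need a large polynomial condition number, and they do not determine the dependence on smaller condition numbers. Part (e) does not reach the nuclear norm. Its linear sketching complexity was recently determined up to logarithmic factors [Y], but its communication complexity is not settled here.
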